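\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\bt}{\mathbf t}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
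\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Allard regularity under the atomic condition and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allard's $\ve$-regularity theorem is shown to hold, in all dimensions and codimensions, for every $C^{2,\beta}$ anisotropic integrand that satisfies the atomic condition and the Legendre--Hadamard condition. For $C^2$ integrands, the same is true if the atomic condition is replaced by the strong exposed condition. This removes the quadratic exposed condition from a theorem of De Rosa, Firester, and Tsiamis. We also obtain the optimal H\"older exponent and a linear estimate. The result is uniform on a $C^2$ neighborhood of the integrand, and so it applies to an open set of integrands that violate the atomic condition.
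\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the condition which characterizes the anisotropic version of Allard's rectifiability theorem also yields his regularity theorem~\cite{All72}, provided that the integrand is of class $C^{2,\beta}$ and that its linearized Euler--Lagrange system is elliptic. An integral $m$-varifold with anisotropic mean curvature in $L^p$, $p>m$, is then a $C^{1,1-m/p}$ graph wherever it is close to a plane of multiplicity one.

Anisotropic energies have in general no monotonicity formula, and for a long time the only regularity theorem for varifolds was that of Allard~\cite{All86}, for hypersurfaces with a lower density bound. In higher codimension, De Philippis, De Rosa, and Ghiraldin~\cite{DDG} identified the atomic condition (AC) as necessary and sufficient for the rectifiability theorem. De Rosa and Tione~\cite{DT} obtained partial regularity of Lipschitz graphs under a stronger hypothesis, the uniform version of their scalar atomic condition (SAC). Lower density bounds became available through the anisotropic Michael--Simon inequality. After work of De Philippis--Pigati~\cite{DP} and Firester--Tsiamis~\cite{FT}, it was proved for all AC integrands by De Philippis, Gennaioli, Pigati, and Rindler~\cite{DGPR}, with methods from Gennaioli and Rindler's solution of the vanishing mass conjecture~\cite{GR}.

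The closest earlier result is due to De Rosa, Firester, and Tsiamis~\cite[Theorem 1.1]{DFT}. They prove $\ve$-regularity in every codimension for $C^2$ integrands satisfying the quadratic exposed condition (QEC) of Jakimiuk, Kolasi\'nski, and Le\'sniak~\cite{JKL}. This is a quantitative form of the strong exposed condition (SEC), and
\[
\mathrm{QEC}\Longrightarrow\mathrm{SEC}\Longrightarrow\mathrm{AC},\qquad \mathrm{SAC}\Longrightarrow\mathrm{SEC},\qquad \mathrm{QEC}\Longrightarrow\mathrm{LH},
\]
where LH is the strict Legendre--Hadamard condition; see Definition~\ref{def:conditions}, \cite{JKL}, and \cite[Proposition 2.1]{DFT}. It is not known whether AC implies SEC. The proof in~\cite{DFT} rests on a Caccioppoli inequality. By~\cite{JKL}, the validity of that inequality for all varifolds is equivalent to QEC, so a larger class of integrands calls for a different mechanism.

Our main result is the following.

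\begin{theorem}\label{thm:main}
Let $1\le m<N$, $p\in(m,\infty)$, $\alpha:=1-\frac mp$, and $\kappa\in(0,1)$. Suppose that $\Psi\in C^2(\G(N,m),(0,\infty))$ satisfies \textup{LH} and one of the following:
\begin{enumerate}
\item[(a)] $\Psi$ satisfies \textup{AC} and is of class $C^{2,\beta}$ for some $\beta\in(0,1)$;
\item[(b)] $\Psi$ satisfies \textup{SEC}.
\end{enumerate}
Then there are a $C^2$ neighborhood $\cU$ of $\Psi$ and constants $\ve_\star,\gamma_\star,C>0$, depending only on $\Psi,p,\kappa$, for which the following is true.

Let $\Phi\in\cU$ and $S_0\in\G(N,m)$. Let $V$ be an integral $m$-varifold in $B_{2r}(x_0)$ with $\Phi$-mean curvature $H_\Phi$, such that $x_0\in\spt\|V\|$, $\|V\|(B_{2r}(x_0))\le(2-\kappa)\omega_m(2r)^m$, and
\[
\cE:=\Bigl(r^{-m}\int_{B_{2r}(x_0)}|T_xV-S_0|^2\,d\|V\|\Bigr)^{\frac12}+r^{\alpha}\|H_\Phi\|_{L^p(B_{2r}(x_0),\|V\|)}\le\ve_\star .
\]
In orthonormal coordinates with $x_0=0$ and $S_0=\R^m\times\{0\}$, the varifold $V$ coincides in $B_{\gamma_\star r}$ with the multiplicity-one graph of a map $f\in C^{1,\alpha}(B^m_{\gamma_\star r};\R^{N-m})$, and
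\begin{equation}\label{eq:main}
f(0)=0,\qquad r^{-1}\|f\|_{L^\infty}+\|Df\|_{L^\infty}+r^\alpha[Df]_{C^{0,\alpha}}\le C\cE .
\end{equation}
\end{theorem}

Case (b) contains \cite[Theorem 1.1]{DFT}; the case $p=\infty$ of that theorem follows from H\"older's inequality. That theorem is stated for mass ratio close to one, with an exponent below $\frac12(1-\frac mp)$, and with an unspecified modulus in place of $C\cE$. The condition LH cannot be dropped: for an AC integrand of class $C^{2,\beta}$, the conclusion of Theorem~\ref{thm:main} holds \emph{if and only if} LH does (Remark~\ref{rmk:final}).

Our second result shows that the class of integrands has really grown. It also shows that AC, which is necessary for the rectifiability theorem, is not necessary for the regularity of integral varifolds.

\begin{theorem}\label{thm:examples}
For $2\le m\le N-2$, there is a smooth integrand $\Psi$ on $\G(N,m)$ that satisfies \textup{SAC} and \textup{LH} but not \textup{QEC}. Every $C^2$ neighborhood of $\Psi$, in particular the one given by Theorem~\ref{thm:main}, contains a nonempty open set of integrands that violate \textup{AC}.
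\end{theorem}

\subsection{Ideas and strategy of the proofs}
We measure the tilt-excess in $L^q$ with $1<q<2$. The Caccioppoli inequality is replaced by a qualitative statement, Proposition~\ref{prop:key}: along a blow-up sequence, the mass carried by tangent planes at a fixed distance from the reference plane is of lower order than the excess. Given this, the Lipschitz approximations converge strongly in $W^{1,q}$ after normalization, and the excess decays by the linear theory.

Under SEC, one test field proves Proposition~\ref{prop:key}. Under AC alone, we suppose that it fails and choose a counterexample for which the stresses of the offending planes span a space $W$ of least dimension. These planes occur over sets of vanishing measure. We show that some local average of the stress must then be close to the wave cone of the linearized equations. The atomic condition forces such an average onto the boundary of the convex cone generated by the stresses in $W$. Rescaling at that location gives a counterexample inside a supporting hyperplane, which contradicts the minimality of $W$.

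The local average is provided by Lemma~\ref{lem:vanishing}, a variant of the vanishing mass theorem of Gennaioli and Rindler~\cite{GR}. Its underlying idea, that the polar of a measure has bounded total oscillation along a smoothing semigroup, is theirs; see also~\cite{DGPR}. They treat first-order differential constraints by means of the heat flow. Our constraints are nonlocal and hold up to $L^2$ errors, so we give a complete proof, using the Poisson kernel.

\section{Preliminaries}

Put $\G:=\G(N,m)$ and $n:=N-m$. Planes are identified with orthogonal projections, and matrices carry the Frobenius norm. An \emph{integrand} is a positive $C^2$ function $\Psi$ on $\G$, extended to an even, one-homogeneous function of simple $m$-vectors. If $\xi_S$ is a unit $m$-vector spanning $S$, the stress $B_\Psi(S)\in\R^{N\times N}$ is defined by
\[
\la B_\Psi(S),L\rg=\tfrac{d}{dt}\big|_{t=0}\Psi\bigl((I+tL)_*\xi_S\bigr).
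\]
The matrix $\Pi_S:=B_\Psi(S)^t/\Psi(S)$ is a projection onto $S$; see \cite{DDG,JKL}. Thus
\begin{equation}\label{eq:proj}
B_\Psi(S)S=B_\Psi(S),\qquad SB_\Psi(S)=\Psi(S)S .
\end{equation}
A varifold $V$ has $\Psi$-mean curvature $H$ if $\int\la B_\Psi(S),Dg\rg\,dV=-\int H\cdot g\,d\|V\|$ for all $g\in C^1_c$.

\begin{definition}\label{def:conditions}
An integrand $\Psi$ satisfies
\begin{itemize}
\item AC, if $\int B_\Psi\,d\nu$ has rank greater than $m$ for every probability measure $\nu$ on $\G$ that is not a Dirac mass;
\item SEC, if for each $S_0\in\G$ there is a matrix $\cN$ with $|\cN|=1$, $\cN S_0=0$, and $\la\cN,B_\Psi(S)\rg>0$ for all $S\ne S_0$;
\item QEC, if moreover $\la\cN,B_\Psi(S)\rg\ge c|S-S_0|^2$ with a uniform $c>0$;
\item SAC, if $m-\tr(\Pi_S\Pi_{S_0})>0$ whenever $S\neq S_0$;
\item LH, if $\frac{d^2}{dt^2}\big|_{t=0}\Psi((v_1+tw)\wedge v_2\wedge\dots\wedge v_m)>0$ whenever $w,v_1,\dots,v_m$ are linearly independent.
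\end{itemize}
\end{definition}

Until the end of the proof of Theorem~\ref{thm:main}, $\Psi$ satisfies the hypotheses of that theorem; in particular, it satisfies AC. We fix
\[
q\in(1,2)\quad\text{with}\quad q\le p,\qquad\text{and}\quad q\le1+\beta\ \text{ in case (a)},
\]
and write $q'$ for the conjugate exponent.

\subsection{Graph coordinates}
Write $x=(z,y)\in\R^m\times\R^n$, $\pi(x):=z$, and $T:=\R^m\times\{0\}$. Let $\bD_r(z)$ be the open ball in $\R^m$ and $\bC_r(z):=\bD_r(z)\times\R^n$; the center is omitted when it is $0$. We denote the Lebesgue measure of $\Gamma\subset\R^m$ by $|\Gamma|$, and the blocks of $M\in\R^{N\times N}$ by $M_{11},M_{12},M_{21},M_{22}$. For $X\in\R^{n\times m}$, set $\cA(X):=\sqrt{\det(I+X^tX)}$ and $F(X)=F_\Psi(X):=\Psi(\gr X)\cA(X)$. Then
\begin{equation}\label{eq:graph}
\cA(X)B_\Psi(\gr X)=\begin{pmatrix}F(X)I-X^tDF(X)\\ DF(X)\end{pmatrix}\begin{pmatrix}I&X^t\end{pmatrix},
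\end{equation}
and LH at $\gr X$ says that $D^2F(X)$ is positive on matrices of rank one.

For $R\in GL(N)$, let $\Psi^R(\xi):=\Psi(R^{-1}_*\xi)$. Then $|R_*\xi_S|\,B_{\Psi^R}(R(S))=R^{-t}B_\Psi(S)R^t$. Hence AC, SEC, and LH pass to $\Psi^R$, and the $\Psi^R$-mean curvature of $R_\#V$ is pointwise comparable to the $\Psi$-mean curvature of $V$. We call $\Psi$ \emph{normalized} if $B_\Psi(T)=T$, that is, $F(0)=1$ and $DF(0)=0$. Given $S\in\G$, the integrand $\Psi^R/\Psi(S)$ is normalized if $R$ maps $S$ isometrically onto $T$ and $\ker\Pi_S$ isometrically onto $T^\perp$. These maps $R$ and their inverses are bounded uniformly in $S$, and uniformly over integrands near $\Psi$.

For normalized $\Psi$, put $A:=D^2F(0)$, viewed as an endomorphism of $\R^{n\times m}$. By~\eqref{eq:graph},
\begin{equation}\label{eq:J}
\cA(X)B_\Psi(\gr X)=T+JX+o(|X|),\qquad JX:=\begin{pmatrix}0&X^t\\ AX&0\end{pmatrix}.
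\end{equation}
In case (a), the remainder is $O(|X|^q)$.

\subsection{Density and compactness}
We use the following theorem \cite[Theorem 1.1]{DGPR}. Let $\mathcal K\subset\R^{N\times N}$ be a compact convex set of matrices of rank at least $m$. Let $\mu=\theta\mathcal H^m\mres M$ be a finite positive measure with $\mathcal H^m(M)<\infty$, and let $P:M\to\mathcal K$ be such that $\dv(P\mu)$ is a finite measure. Then
\begin{equation}\label{eq:MS}
\mu(\R^N)\le C(\mathcal K)\,\mathcal H^m(M)^{1/m}\,|\dv(P\mu)|(\R^N).
\end{equation}

\begin{lemma}\label{lem:density}
There are $c_0,\ve_0>0$ such that the following holds for all $\Phi$ sufficiently close to $\Psi$ in $C^1$. If $V$ is integral in $B_s(x)$, $x\in\spt\|V\|$, and $s^\alpha\|H_\Phi\|_{L^p(B_s(x))}\le\ve_0$, then $\|V\|(B_s(x))\ge c_0s^m$.
\end{lemma}

\begin{proof}
By AC, we can take for $\mathcal K$ a small closed neighborhood of the convex hull of $B_\Psi(\G)$. It contains $B_\Phi(\G)$ when $\Phi$ is close to $\Psi$. Let $u(t):=\|V\|(B_t(x))$. Then~\eqref{eq:MS} gives $u\le Cu^{1/m}(u'+\|H_\Phi\|_{L^p}u^{1-1/p})$ for a.e.\ $t<s$. We may assume $u(s)\le s^m$. For small $\ve_0$ the last term can then be absorbed, so $(u^{1/m})'\ge c$, and we integrate.
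\end{proof}

We also use Allard's strong constancy lemma \cite[1.(4)]{All86} in the following form. If $u_k\ge0$ are bounded in $L^1$ of a ball and $|\int u_k\dv g|\le o(1)\|g\|_{C^1}$ for all $g\in C^1_c$, then a subsequence converges to a constant in $L^1_{\rm loc}$.

\begin{lemma}\label{lem:compact}
Let $\Psi_k\to\Psi$ in $C^2$. Let $V_k$ be integral varifolds of bounded mass in a convex open set $U$, with $\Psi_k$-mean curvature $H_k$, and suppose that $\|H_k\|_{L^p}+\int|S-T|\,dV_k\to0$. Then a subsequence converges in $U$ to a locally finite sum of planes parallel to $T$ with integer multiplicities, and the supports converge locally in the Hausdorff sense.

If moreover $U=B_1$, $0\in\spt\|V_k\|$, and $\|V_k\|(B_1)\le(2-\frac\kappa2)\omega_m$, then the limit equals $v(T,1)$ in $B_\varrho$, where $\varrho=\varrho(m,\kappa)\in(0,1)$.
\end{lemma}

\begin{proof}
Any limit has the form $V=\|V\|\otimes\delta_T$. Testing with horizontal fields and using~\eqref{eq:proj}, we find $\nabla_z\|V\|=0$, so locally $\|V\|=\cL^m\otimes\sigma$. Lemma~\ref{lem:density} gives the convergence of the supports, and shows that each point of $\spt\sigma$ is an atom of mass at least $c_0/\omega_m$. Thus $V$ is a locally finite sum of planes with constant multiplicities.

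Restrict $V_k$ to a small bounded cylinder centered on one of these planes, whose closure meets no other. Let $u_k(z)$ be the number of points over $z$, counted with multiplicity. For large $k$, the fields $(g(z),0)$ are admissible after a vertical cutoff. The area formula and~\eqref{eq:proj} give $|\int u_k\dv g|\le o(1)\|g\|_{C^1}$. Hence the integer-valued functions $u_k$ converge in $L^1_{\rm loc}$ to the multiplicity of the plane, which is therefore an integer.

For the last claim, $T$ occurs in the limit, and the mass bound forces its multiplicity to be one. It also excludes a second plane meeting $B_\varrho$ if $(1-\varrho^2)^{m/2}>1-\frac\kappa2$.
\end{proof}

\subsection{Lipschitz approximation}

\begin{definition}
A \emph{flat sequence} consists of integrands $\Psi_k\to\Psi$ in $C^2$, integral varifolds $V_k$ of bounded mass in $\bC_4$ with $\Psi_k$-mean curvature $H_k$, and positive numbers $a_k\to0$, such that
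\[
V_k\rightharpoonup v(T,1),\qquad\sup_{\spt\|V_k\|}|y|\to0,\qquad\int|S-T|^q\,dV_k+\|H_k\|_{L^p}^q\le a_k .
\]
It is \emph{normalized} if all the $\Psi_k$ are.
\end{definition}

Until the end of Section~\ref{sec:conc}, constants may depend on the flat sequence, but not on $k$. For a bounded Borel function $\varphi$ on $\G$, let $[\varphi]_k$ be the image of $\varphi(S)V_k$ under $(x,S)\mapsto\pi(x)$. Set
\[
\bt_k^\delta:=[1_{\{|S-T|>\delta\}}]_k,\qquad\text{so that}\qquad\bt_k^\delta(\bD_4)\le\delta^{-q}a_k .
\]
The next lemma is a form of Allard's approximation \cite[2.6]{All86}. As in the truncation lemma of Friesecke, James, and M\"uller~\cite{FJM}, only large slopes enter the error.

\begin{lemma}\label{lem:lip}
Given a flat sequence and $L\in(0,1]$, there are $\delta,C>0$ such that the following holds for large $k$. There are a compact set $K_k\subset\overline\bD_3$ and an $L$-Lipschitz map $f_k:\R^m\to\R^n$, with $\sup|f_k|\to0$, such that $V_k=v(\gr f_k,1)$ over $K_k$, and the measure
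\[
\bb_k:=(\cL^m+\pi_\#\|V_k\|)\mres(\bD_3\setminus K_k)
\]
has mass at most $C\,\bt_k^\delta(\bD_{7/2})$.
\end{lemma}

\begin{proof}
For $z\in\overline\bD_3$ and $r\le\frac12$, call $\bD_r(z)$ \emph{good} if
\[
\tfrac12\le\frac{\|V_k\|(\bC_r(z))}{\omega_mr^m}\le\tfrac32,\qquad\|V_k\|(\bC_{r/2}(z))>0,\qquad\operatorname*{osc}_{\spt\|V_k\|\cap\bC_r(z)}y\le Lr .
\]
For large $k$, all discs with $r\in[\frac14,\frac12]$ are good. We claim that, for some $\delta>0$ and all large $k$, if $\bD_r(z)$ is good and $\bt_k^\delta(\bD_r(z))\le\delta r^m$, then $\bD_{r/2}(z)$ is good. Otherwise, take counterexamples with $\delta\to0$ and $k\to\infty$, rescale them to $\bC_1$, and translate them into $\{|y|\le1\}$. By Lemma~\ref{lem:compact}, they subconverge to a sum of planes. The sum is nonempty and has total multiplicity at most $\frac32$, so it is one plane of multiplicity one. The convergence of masses and supports makes the half disc good, a contradiction.

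Let $K_k$ be the set of $z\in\overline\bD_3$ such that $\bt_k^\delta(\bD_r(z))\le\delta r^m$ for all $r\le\frac12$. All discs centered in $K_k$ are good. Thus exactly one point $(z,f_k(z))$ of the support lies over each $z\in K_k$, and $f_k$ is $L$-Lipschitz; for points at distance at least $\frac12$ we use that the height tends to zero. Extend $f_k$ by Kirszbraun's theorem and truncate. The integer multiplicity $\theta$ of $V_k$ on the graph satisfies $\theta\cA(Df_k)\in[\frac12,\frac32]$ a.e.\ in $K_k$, so $\theta=1$.

For $z\in\bD_3\setminus K_k$, let $r_z$ be the supremum of the radii $r\le\frac12$ with $\bt_k^\delta(\bD_r(z))>\delta r^m$. All larger discs centered at $z$ are good, and the total mass is bounded. Hence $\bb_k(\bD_{5r_z}(z))\le Cr_z^m\le C\delta^{-1}\bt_k^\delta(\bD_{r_z}(z))$, and Vitali's covering lemma concludes the proof.
\end{proof}

For a matrix-valued measure on $\R^m$, let $\dv$ denote the row-wise divergence of its first $m$ columns. Testing with fields that depend only on $z$ gives
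\begin{equation}\label{eq:div}
\dv[B_{\Psi_k}]_k=h_k:=\pi_\#(H_k\|V_k\|),
\end{equation}
and H\"older's inequality gives
\begin{equation}\label{eq:h}
\|h_k\mres K_k\|_{L^q}\le C\|H_k\|_{L^p},\qquad|h_k|(\bD_3\setminus K_k)\le C\|H_k\|_{L^p}\,\bb_k(\bD_3)^{1/q'} .
\end{equation}

Now take a normalized flat sequence and $L=1$. Define measures on $\bD_3$, extended by zero, by
\[
\mu_k:=|Df_k|^q\cL^m+\bb_k,\qquad G_k:=[B_\Psi]_k-(T+JDf_k)\cL^m .
\]
Then $\mu_k(\bD_3)\le Ca_k$, and $[\,|S-T|^q]_k\le C\mu_k$ on $\bD_3$. The normalization and~\eqref{eq:proj} imply
\begin{equation}\label{eq:diff}
|(B_{\Psi_k}-B_\Psi)(S)|\le C\|\Psi_k-\Psi\|_{C^2}|S-T|,\qquad|(B_{\Psi_k}-B_\Psi)(S)T^\perp|\le C\|\Psi_k-\Psi\|_{C^2}|S-T|^2 .
\end{equation}
Because $q<2$, the last $n$ columns of $G_k$ are weakly small compared with $\mu_k$.

\begin{lemma}\label{lem:columns}
Let $k$ be large and $\eta>0$ small. Suppose that $\bD_{2s}(z)\subset\bD_3$ and $\mu_k(\bD_{2s}(z))\le\eta^{m+q}s^m$. Let $\bar f$ be the mean of $f_k$ on $\bD_{2s}(z)$. Then:
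\begin{enumerate}
\item[(i)] $|y-\bar f|\le C\eta s$ on $\spt\|V_k\|\cap\bC_s(z)$;
\item[(ii)] for every $\phi\in C^1_c(\bD_s(z))$,
\[
\Bigl|\int\phi\,dG_k\,T^\perp\Bigr|\le C\bigl(\eta^{2-q}+\|\Psi_k-\Psi\|_{C^2}\bigr)\,s\|\nabla\phi\|_\infty\bigl(\mu_k(\bD_{2s}(z))+a_ks^m\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu:=\mu_k(\bD_{2s}(z))$. Poincar\'e's inequality gives $\int_{\bD_{2s}(z)}|f_k-\bar f|^q\le Cs^q\mu$. Since $f_k$ is $1$-Lipschitz, $|f_k-\bar f|\le C\eta s$ on $\bD_{2s}(z)$. For $x\in\spt\|V_k\|\cap\bC_s(z)$, let $d:=\min\{s,\dist(x,\gr f_k)\}$. All the mass in $B_d(x)$ lies over the complement of $K_k$. Lemma~\ref{lem:density} gives $c_0d^m\le\mu$, and (i) follows.

Combining the uniform bounds with the $L^q$ bound, we get
\begin{equation}\label{eq:qprime}
\|f_k-\bar f\|_{L^{q'}(\bD_s(z))}+\|y-\bar f\|_{L^{q'}(\bC_s(z),\|V_k\|)}\le C\eta^{2-q}s\,\mu^{1/q'} .
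\end{equation}
Test the first variation with $\phi\,(y_j-\bar f_j)e_i$ for $1\le i\le N$, and integrate by parts on $\R^m$. Regarding $\nabla\phi$ as a vector in $T$, we obtain
\begin{align*}
\int\phi\,B_{\Psi_k}e_{m+j}\,dV_k&=-\int(y_j-\bar f_j)(B_{\Psi_k}\nabla\phi+\phi H_k)\,dV_k,\\
\int\phi\,(JDf_k)e_{m+j}\,d\cL^m&=-\int(f_{k,j}-\bar f_j)\nabla\phi\,d\cL^m .
\end{align*}
Subtract these identities. Over $K_k$, use $|\cA(Df_k)B_{\Psi_k}(\gr Df_k)-T|\le C|Df_k|$. Over its complement, estimate the two integrals separately. By H\"older's inequality and~\eqref{eq:qprime}, the difference is at most
\[
C\eta^{2-q}s\|\nabla\phi\|_\infty\,\mu^{1/q'}\bigl(\mu^{1/q}+s\|H_k\|_{L^q(\bC_s(z))}\bigr).
\]
Since $\|V_k\|(\bC_s(z))\le Cs^m$ and $p>m$, we have $s^q\|H_k\|^q_{L^q(\bC_s(z))}\le Ca_ks^m$. Finally, \eqref{eq:diff} lets us replace $B_{\Psi_k}$ by $B_\Psi$.
\end{proof}

\section{Non-concentration of the tilt-excess}\label{sec:conc}

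The following statement takes the place of the Caccioppoli inequality.

\begin{proposition}\label{prop:key}
For every normalized flat sequence and every $\delta>0$, we have $\bt_k^\delta(\bD_{7/2})=o(a_k)$.
\end{proposition}

A fixed translation and dilation of a flat sequence, restricted to $\bC_4$, is flat after $a_k$ is multiplied by a constant. By a finite covering, it is therefore enough to prove that $\bt_k^\delta(\bD_1)=o(a_k)$.

\begin{proof}[Proof of Proposition~\ref{prop:key} in case \textup{(b)}]
Let $\cN=\cN T^\perp$ be given by SEC at $T$. The function $\la\cN,B_\Psi\rg$ attains its minimum $0$ at $T$, so $\la\cN,JX\rg=0$ for all $X$, by~\eqref{eq:J}. Thus
\[
\la\cN,G_kT^\perp\rg=[\la\cN,B_\Psi\rg]_k\ge c_\delta\bt_k^\delta\quad\text{on }\bD_3 .
\]
Apply Lemma~\ref{lem:columns}(ii) with $z=0$, $s=\frac32$, $\eta^{m+q}=Ca_k$, and $\phi\ge1_{\bD_1}$.
\end{proof}

\subsection{A vanishing mass lemma}
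For a measure $\sigma$ on $\R^m$, let $\sigma(z,t):=(\mathcal P_t*\sigma)(z)$ be its harmonic extension to $\{t>0\}$, and let $\cM\sigma$ be its Hardy--Littlewood maximal function. The Poisson kernel $\mathcal P_t(z)$ is comparable to $t(t+|z|)^{-m-1}$. So for $\sigma\ge0$,
\begin{equation}\label{eq:dyadic}
\sigma(z,t)\simeq\sum_{j\ge0}2^{-j}(2^jt)^{-m}\sigma(\bD_{2^jt}(z)).
\end{equation}
If $\mathfrak m$ is smooth on $\R^m\setminus\{0\}$ and positively homogeneous of degree $s>0$, a dyadic decomposition in frequency gives
\begin{equation}\label{eq:kernel}
\bigl|\bigl(\mathfrak m(\xi)e^{-|\xi|}\bigr)^\vee(z)\bigr|\le C(1+|z|)^{-m-s},
\end{equation}
where $C$ is controlled by finitely many derivatives of $\mathfrak m$ on the unit sphere. For $s=1$ the right-hand side is comparable to $\mathcal P_1$, which is the reason for using the Poisson kernel. We refer to~\cite[Chapters I--II]{Stein} for the standard facts on singular integrals and Carleson measures used below.

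\begin{lemma}\label{lem:vanishing}
Let $b:\R^m\setminus\{0\}\to\R^{d'\times d}$ be smooth and positively $0$-homogeneous. Let $u_k$ be $\R^d$-valued measures and $\theta_k,\rho_k$ nonnegative measures on $\R^m$, with $|u_k|\le\rho_k$ and $\theta_k\le\rho_k$. Suppose that, for some numbers $a_k>0$ and Borel sets $\Gamma_k$,
\[
\rho_k(\R^m)+|\Gamma_k|\le C_0a_k,\qquad\theta_k(\Gamma_k)\ge a_k/C_0,\qquad\|b\,\widehat u_k\|_{L^2}^2=o(a_k).
\]
Then there is $c>0$ such that for every $\ve>0$ there is $\lambda_\ve>0$ with the following property. If $O_k$ are open sets with $|O_k|\le a_k/\ve$ for large $k$, then for every large $k$ there is a point $(z,t)$ with $\bD_t(z)\not\subset O_k$ and
\[
\rho_k(z,t)\ge\lambda_\ve,\qquad\theta_k(z,t)\ge c\,\rho_k(z,t),\qquad\min_{|\xi|=1}|b(\xi)u_k(z,t)|\le\ve\rho_k(z,t).
\]
\end{lemma}

\begin{proof}
We drop the index $k$. The operators $\nabla$ and $\Delta$ act in $(z,t)$. Put $\psi:=\theta/\rho$ on the half-space.

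\smallskip\noindent\textbf{Step 1: The variance.}
Let $w:=(u,\theta)$. At a given point $(z,t)$, freeze $P:=w(z,t)/\rho(z,t)$ and define
\[
v(z,t):=\Bigl(\mathcal P_{t/2}*\frac{|w-P\rho|^2}{\rho}(\cdot,\tfrac t2)\Bigr)(z)=\Bigl(\mathcal P_{t/2}*\frac{|w|^2}{\rho}(\cdot,\tfrac t2)\Bigr)(z)-\frac{|w|^2}{\rho}(z,t).
\]
The function $t\mapsto\int|w|^2\rho^{-1}dz$ takes values in $[0,2C_0a]$. The integral in $dt/t$ telescopes, so
\begin{equation}\label{eq:budget}
\iint v\,\frac{dz\,dt}t\le Ca .
\end{equation}
For a smooth $0$-homogeneous symbol $\mathfrak m$, the bound~\eqref{eq:kernel} with $s=1$ and the Cauchy--Schwarz inequality give, at the point $(z,t)$,
\begin{equation}\label{eq:pointwise}
t\,|\nabla\mathfrak m(D)(w-P\rho)|\le C\,\mathcal P_{t/2}*|(w-P\rho)(\cdot,\tfrac t2)|\le C\sqrt{\rho v}.
\end{equation}
Taking $\mathfrak m$ constant, we find
\begin{equation}\label{eq:psi}
t^2\rho|\nabla\psi|^2\le Cv .
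\end{equation}

Let $\Sigma$ be the set of points where $\min_{|\xi|=1}|b(\xi)u|>\ve\rho$. At such a point, freeze $P':=u/\rho$ and set $\mathfrak n(\xi):=(b(\xi)P')^t/|b(\xi)P'|^2$. Its derivatives on the sphere are bounded in terms of $b$ and $\ve$. Since $\mathfrak n\,bP'=1$,
\[
\rho=\mathfrak n(D)e-(\mathfrak nb)(D)(u-P'\rho),\qquad e:=b(D)u\in L^2 .
\]
By~\eqref{eq:kernel} with $s=\frac12$, we have $t|\nabla\mathfrak n(D)e|\le C_\ve g$, where
\[
g(\cdot,t):=t^{-m}(1+|\cdot|/t)^{-m-\frac12}*\bigl|(t|D|)^{\frac12}e(\cdot,\tfrac t2)\bigr| .
\]
The function $g$ does not depend on $P'$, and Plancherel's theorem gives $\iint g^2\,dz\,dt/t\le C\|e\|_{L^2}^2=o(a)$. Together with~\eqref{eq:pointwise}, this yields
\begin{equation}\label{eq:elliptic}
t^2|\nabla\rho|^2/\rho\le C_\ve(v+g^2/\rho)\qquad\text{on }\Sigma .
\end{equation}

\smallskip\noindent\textbf{Step 2: Crossing a level.}
For $\lambda>0$, let
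\[
\Omega_\lambda:=\{\lambda<\rho<2\lambda\},\qquad d\nu_\lambda:=1_{\Omega_\lambda}\,t|\nabla\rho|^2\rho^{-1}\,dz\,dt .
\]
If $U$ is smooth with compact support in $\{t\ge t_0\}$, then
\begin{equation}\label{eq:green}
\int U(z,t_0)\,dz=\iint_{t>t_0}(t-t_0)\Delta U\,dz\,dt .
\end{equation}
Take $U=\lambda\varphi(\rho/\lambda)$, where $\varphi$ is smooth and convex, vanishes near $0$, grows linearly, and has $\varphi''\ge1$ on $[1,2]$. Letting $t_0\downarrow0$ shows that $\nu_\lambda$ has mass at most $Ca$.

Next, $\lambda e^{-\rho/\lambda}$ is subharmonic and bounded by $\lambda$, and its Laplacian is at least $e^{-2}|\nabla\rho|^2/\rho$ on $\Omega_\lambda$. Integrating this Laplacian against $t-t_0$ times a cutoff gives $\nu_\lambda(\bD_r(z)\times(0,r))\le C\lambda r^m$. Thus $\nu_\lambda$ is a Carleson measure, and
\begin{equation}\label{eq:tent}
\nu_\lambda(\{(z,t):\bD_t(z)\subset O\})\le C\lambda|O|\le C\lambda a/\ve .
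\end{equation}

Finally, take $U=\theta\,\chi(\rho/\lambda)$, where $\chi$ is smooth and increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. Then
\[
U\ge(\theta-2\lambda)_+,\qquad|\Delta U|\le C1_{\Omega_\lambda}\bigl(|\nabla\psi||\nabla\rho|+\psi|\nabla\rho|^2/\rho\bigr).
\]
Integrate the first inequality over an open neighborhood of $\Gamma$ of measure at most $2C_0a$. For $\lambda\le1/(8C_0^2)$, this gives $\liminf_{t_0\downarrow0}\int U(z,t_0)\,dz\ge a/(2C_0)$. By \eqref{eq:green}, \eqref{eq:psi}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cross}
a\le C\int\psi\,d\nu_\lambda+C\Bigl(a\iint_{\Omega_\lambda}v\,\frac{dz\,dt}{t}\Bigr)^{\frac12}.
\end{equation}

\smallskip\noindent\textbf{Step 3: Choice of the level.}
Fix $\lambda_0\le1/(8C_0^2)$ and an integer $I$, and set $\lambda_\ve:=2^{-I}\lambda_0$. By~\eqref{eq:budget}, one of the levels $\lambda=2^{-i}\lambda_0$, $1\le i\le I$, satisfies $\iint_{\Omega_\lambda}v\,dz\,dt/t\le Ca/I$. If the required point does not exist, then $\Omega_\lambda$ is covered by $\{\psi<c\}$, the set in~\eqref{eq:tent}, and $\Sigma$. Then \eqref{eq:cross} and~\eqref{eq:elliptic} give
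\[
1\le Cc+C\lambda_0/\ve+C_\ve\bigl(I^{-1}+o(1)/\lambda_\ve\bigr)+CI^{-1/2},
\]
with $C$ independent of $\ve$. Choosing first $c$, then $\lambda_0$, and then $I$, we get a contradiction for large $k$.
\end{proof}

\subsection{Non-concentration under the atomic condition}

\begin{proof}[Proof of Proposition~\ref{prop:key} in case \textup{(a)}]
Write $B:=B_\Psi$. All flat sequences in this proof are normalized and have the same limit integrand $\Psi$. By~\eqref{eq:J},
\begin{equation}\label{eq:G}
|G_k|\le C\mu_k .
\end{equation}
This is the only use of the H\"older continuity of $D^2\Psi$.

\smallskip\noindent\textbf{Step 1: A minimal counterexample.}
Say that a flat sequence \emph{concentrates} if $\liminf a_k^{-1}\bt_k^\delta(\bD_1)>0$ for some $\delta>0$. Say that it is \emph{carried} by a linear subspace $W\subset\R^{N\times N}$ containing $T=B(T)$ if
\[
V_k(\bC_4\times Y)=o(a_k)\quad\text{for every compact }Y\subset\G\setminus B^{-1}(W).
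\]
Every flat sequence is carried by $\R^{N\times N}$. Suppose that the proposition fails. Choose a concentrating sequence, with its number $\delta$, and a subspace $W$ that carries it, so that $\dim W$ is as small as possible. Put $Z:=B^{-1}(W)$. Then $W=\operatorname{span}B(Z)$ and $Z\ne\{T\}$. Let $\cC$ be the convex cone of finite nonnegative combinations of $-T$ and the elements of $B(Z)$. Its dual cone is
\[
\cC^*=\{\ell\in\R^{N\times N}:\la\ell,T\rg=0,\ \la\ell,B(S)\rg\ge0\text{ for all }S\in Z\}.
\]
The atomic condition enters through the following fact.

\smallskip\noindent\emph{Claim.} Suppose that $\la\ell,M\rg\ge0$ for all $\ell\in\cC^*$, and that
\begin{equation}\label{eq:wave}
M\xi=0\quad\text{and}\quad M(T^\perp)\subset\R\xi\qquad\text{for some unit vector }\xi\in T .
\end{equation}
Then $\la\ell,M\rg=0$ for some $\ell\in\cC^*$ that is not orthogonal to $W$.

\smallskip
Indeed, $M\in\overline\cC$. If there is no such $\ell$, then $M$ is an interior point of $\overline\cC$ relative to $W$, and hence, by convexity, of $\cC$. Pick $S_1\in Z\setminus\{T\}$. Then $M-c_1B(S_1)\in\cC$ for some $c_1>0$. So, for large $t$, the matrix $M+tT$ is a finite positive combination of stresses in which both $B(S_1)$ and $B(T)$ occur. But $M+tT$ maps the $(n+1)$-dimensional space $\R\xi\oplus T^\perp$ into $\R\xi$, so its rank is at most $m$. This contradicts AC.

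\smallskip\noindent\textbf{Step 2: Linear constraints.}
Call a sequence of vector-valued measures on $\R^m$ \emph{negligible} if it has the form $e_k'+e_k''\cL^m$ with $|e_k'|(\R^m)+\|e_k''\|_{L^2}^2=o(a_k)$. Functions with $\int|e_k|^r=o(a_k)$ for some $r\in[1,2]$ are negligible, as one sees by splitting them at $|e_k|=1$.

Fix $\zeta\in C_c^\infty(\bD_2;[0,1])$ with $\zeta=1$ on $\bD_1$. Set $w_k:=\zeta(f_k-\bar f_k)$, where $\bar f_k$ is the mean on $\bD_3$. Since $\sup|f_k|\to0$ and $q<2$, Poincar\'e's inequality shows that $Dw_k-\zeta Df_k$ is negligible. By~\eqref{eq:diff}, so is $\zeta[B_{\Psi_k}-B]_k$.

Consider $g_k:=\dv\bigl(\zeta([B_{\Psi_k}]_k-T\cL^m)\bigr)$. It is supported in $\bD_2$ and has integral zero. By \eqref{eq:div} and~\eqref{eq:h}, it is the sum of a measure of mass $O(a_k)$ and a function of $L^q$ norm $O(a_k^{1/q})$. Its potential $\nabla\Delta^{-1}g_k$, given by convolution with $c_mz/|z|^m$, is negligible. Indeed, on $\bD_4$, Young's inequality bounds the potential of the measure by $O(a_k)$ in $L^{r}$ for some $r\in(1,2]$, and that of the function by $O(a_k^{1/q})$ in $L^{r}$ for some $r\in(q,2]$. Outside $\bD_4$, the potential is $O(a_k^{1/q}|z|^{-m})$. We conclude that
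\begin{equation}\label{eq:divfree}
\dv(\zeta G_k+e_k+JDw_k)=0\quad\text{on }\R^m,\qquad\text{with $e_k$ negligible.}
\end{equation}
By LH, for $M\in\R^{N\times N}$ and $\xi\ne0$ there is a unique $v\in\R^n$ with $(M_{21}+A(v\otimes\xi))\xi=0$. Define
\[
\mathcal Q(\xi)M:=M+J(v\otimes\xi).
\]
The symbol $\mathcal Q$ is smooth and $0$-homogeneous. Taking the Fourier transform of~\eqref{eq:divfree} gives
\begin{equation}\label{eq:c1}
(\zeta G_k+e_k)^\wedge_{11}\,\xi=0,\qquad\zeta G_k+e_k+JDw_k=\mathcal Q(D)(\zeta G_k+e_k).
\end{equation}

Let $S\mapsto S^Z$ be a Borel choice of a nearest point in $Z$. For $\ell\in\cC^*$ and $\eta>0$, define the nonnegative measures
\[
\gamma_k^{\ell,\eta}:=\zeta\bigl[\la\ell,B(S^Z)\rg1_{\{|S-T|>\eta\}}\bigr]_k,\qquad\bd_k^\eta:=\zeta\bigl[\dist(S,Z)1_{\{|S-T|>\eta\}}\bigr]_k .
\]
Since the sequence is carried by $W$, the mass of $\bd_k^\eta$ is $o(a_k)$ for each fixed $\eta$. This remains true for $\eta=\eta_k$ if $\eta_k\to0$ slowly enough. The measure $\zeta[\la\ell,B\rg1_{\{|S-T|\le\eta_k\}}]_k$ is negligible: its mass outside $K_k$ is $O(\eta_ka_k)$, and its squared $L^2$ norm on $K_k$ is $O(\eta_k^{2-q}a_k)$. Moreover, $\zeta[\la\ell,B\rg]_k=\la\ell,\zeta G_k+\zeta JDf_k\rg$. Therefore
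\begin{equation}\label{eq:c2}
\gamma_k^{\ell,\eta_k}=\la\ell,\mathcal Q(D)(\zeta G_k+e_k)\rg+e_k^\ell,\qquad\text{with $e_k^\ell$ negligible.}
\end{equation}

\smallskip\noindent\textbf{Step 3: A mass bound.}
The operator $\sigma\mapsto\sup_t|\mathcal P_t*\mathcal Q(D)\sigma|$ is bounded on $L^2$. By~\eqref{eq:kernel}, its kernels have gradient at most $C|z|^{-m-1}$, uniformly in $t$. So it also maps finite measures to weak $L^1$. Since $\gamma_k^{\ell,\eta_k}\ge0$, \eqref{eq:c2} and~\eqref{eq:G} give, for fixed $\lambda>0$,
\[
|\{\cM\gamma_k^{\ell,\eta_k}>\lambda\}|\le Ca_k/\lambda+o(a_k).
\]
By the Calder\'on--Zygmund decomposition, every finite measure $\gamma\ge0$ and every Borel set $\Gamma$ satisfy
\[
\gamma(\Gamma)\le C\lambda\bigl(|\Gamma|+|\{\cM\gamma>\lambda\}|\bigr).
\]
For fixed $\eta$ and large $k$, we have $\gamma_k^{\ell,\eta}\le\gamma_k^{\ell,\eta_k}$, and $\gamma_k^{\ell,\eta}$ is concentrated on
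\[
\Gamma_k^\eta:=(\bD_3\setminus K_k)\cup\{z\in K_k:|\gr Df_k(z)-T|>\eta\},\qquad|\Gamma_k^\eta|\le C_\eta a_k .
\]
Letting $k\to\infty$ and then $\lambda\downarrow0$, we get $\limsup_ka_k^{-1}\gamma_k^{\ell,\eta}(\R^m)\le C$, with $C$ independent of $\eta$.

Fix a basis $\{\ell_j\}\subset\cC^*$ of $\operatorname{span}\cC^*$. Replacing $\eta_k$ by a sequence that tends to zero more slowly, we keep~\eqref{eq:c2} and obtain
\begin{equation}\label{eq:gammamass}
\gamma_k^{\ell_j,\eta_k}(\R^m)\le Ca_k\quad\text{for all }j .
\end{equation}
From now on we omit the superscript $\eta_k$.

\smallskip\noindent\textbf{Step 4: An average in the wave cone.}
Let $\mathbf e_k'$ be the part of mass $o(a_k)$ in the decomposition of the negligible sequence $(e_k,(e_k^{\ell_j})_j)$. Set
\[
u_k:=\bigl(\zeta G_k,(\gamma_k^{\ell_j})_j,\mathbf e_k'\bigr),\qquad\theta_k:=\zeta\bt_k^\delta,\qquad\rho_k:=|u_k|+\theta_k+\zeta\mu_k,\qquad\Gamma_k:=\Gamma_k^\delta,
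\]
and
\[
b(\xi)\bigl(G,(\gamma^j)_j,e,(e^j)_j\bigr):=\Bigl((G+e)_{11}\tfrac{\xi}{|\xi|},\ \bigl(\gamma^j-\la\ell_j,\mathcal Q(\xi)(G+e)\rg-e^j\bigr)_j\Bigr).
\]
The sequence concentrates, so by \eqref{eq:G}, \eqref{eq:c1}, \eqref{eq:c2}, and~\eqref{eq:gammamass}, Lemma~\ref{lem:vanishing} applies. Given $\ve$, we use it with
\[
O_k:=\{\cM\mu_k>C\ve\}\cup\{\cM(|\mathbf e_k'|+\bd_k)>\ve\lambda_\ve\}.
\]
For a suitable $C$, this set has measure at most $a_k/\ve$ when $k$ is large.

Let $\ve\downarrow0$ along a sequence, and for each $\ve$ select one sufficiently large index $k$. Along the resulting subsequence we obtain points $(z_k,t_k)$ and unit vectors $\xi_k$. Write $\overline\sigma:=\sigma(z_k,t_k)$ for any measure $\sigma$. Then
\begin{equation}\label{eq:point}
a_k^{1/m}+\overline{|\mathbf e_k'|}+\overline\bd_k+|b(\xi_k)\overline u_k|=o(\overline\rho_k),\qquad\overline\theta_k\ge c\,\overline\rho_k,\qquad\sup_{s\ge t_k}s^{-m}\mu_k(\bD_s(z_k))\to0 .
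\end{equation}
The last property and $\mu_k(\bD_3)\le Ca_k$ imply
\begin{equation}\label{eq:interp}
s^{1-m}\mu_k(\bD_s(z_k))\le Ca_k^{1/m}\qquad\text{for }s\ge t_k .
\end{equation}

We claim that, uniformly over $s\ge t_k$ and $\phi\in C_c^1(\bD_s(z_k))$ with $|\nabla\phi|\le1/s$,
\begin{equation}\label{eq:soft}
s^{-m}\Bigl|\int\phi\zeta\,dG_k\,T^\perp\Bigr|\le o(1)\,s^{-m}(\zeta\mu_k)(\bD_{2s}(z_k))+Ca_k^{1/m}.
\end{equation}
For $s\ge\frac14$, the left-hand side is $O(a_k)$ by~\eqref{eq:G}. If $s<\frac14$ and $\phi\zeta\not\equiv0$, then $\bD_{2s}(z_k)\subset\bD_3$, and we apply Lemma~\ref{lem:columns}(ii) to $\phi\zeta$. Since $s|\nabla(\phi\zeta)|\le\inf_{\bD_{2s}(z_k)}\zeta+Cs$, the claim follows from~\eqref{eq:interp}.

A dyadic partition of unity writes $\mathcal P_{t_k}(z_k-\cdot)$ as $C\sum_{j\ge0}2^{-j}(2^jt_k)^{-m}\phi_j$, where $\phi_j$ is admissible in~\eqref{eq:soft} for $s=2^jt_k$. By \eqref{eq:dyadic} and~\eqref{eq:point}, it follows that $\overline{\zeta G_k}\,T^\perp=o(\overline\rho_k)$.

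Pass to a subsequence along which $\xi_k\to\xi$ and $\overline{\zeta G_k}/\overline\rho_k\to G$, and put $M:=\mathcal Q(\xi)G$. We have just shown that $GT^\perp=0$, and~\eqref{eq:point} gives $G_{11}\xi=0$. By the definitions of $\mathcal Q$ and $J$, the matrix $M$ satisfies~\eqref{eq:wave}. By~\eqref{eq:point} again, $\overline{\gamma_k^\ell}/\overline\rho_k\to\la\ell,M\rg$ for $\ell=\ell_j$, and by linearity for all $\ell\in\cC^*$. These limits are nonnegative. The Claim of Step 1 now provides $\ell\in\cC^*$, not orthogonal to $W$, with
\[
\overline{\gamma_k^\ell}=o(\overline\rho_k).
\]

\smallskip\noindent\textbf{Step 5: A smaller counterexample.}
Choose $Q_k\to\infty$ so slowly that the measure
\[
\sigma_k:=\zeta\mu_k+Q_k(\gamma_k^\ell+\bd_k)+\overline\rho_k\cL^m
\]
satisfies $\overline\sigma_k\le3\overline\rho_k\le C\overline\theta_k$. Comparing the sums~\eqref{eq:dyadic} for $\sigma_k$ and $\theta_k$, we find radii $s_k\ge t_k$ with
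\begin{equation}\label{eq:radius}
\sigma_k(\bD_{4s_k}(z_k))\le C\theta_k(\bD_{s_k}(z_k)).
\end{equation}
Let $a_k':=s_k^{-m}\bt_k^\delta(\bD_{s_k}(z_k)\cap\bD_3)$ and $\zeta_k:=\sup_{\bD_{s_k}(z_k)}\zeta$. Since $\bt_k^\delta\le C\mu_k$ on $\bD_3$, \eqref{eq:point}, \eqref{eq:interp}, and~\eqref{eq:radius} give
\[
a_k'\to0,\qquad s_ka_k'+a_k=o(\overline\rho_k),\qquad\overline\rho_k\le C\zeta_ka_k' .
\]
Hence $a_k=o(a_k')$ and $s_k=o(\zeta_k)$. In particular, for large $k$ we have $\bD_{8s_k}(z_k)\subset\bD_3$, and $\zeta\ge\zeta_k/2$ on $\bD_{4s_k}(z_k)$. Dividing~\eqref{eq:radius} by $\zeta_k$, we obtain
\begin{gather}
\mu_k(\bD_{4s_k}(z_k))\le Ca_k's_k^m,\label{eq:new1}\\
\bigl[\bigl(\la\ell,B(S^Z)\rg+\dist(S,Z)\bigr)1_{\{|S-T|>\eta_k\}}\bigr]_k(\bD_{4s_k}(z_k))=o(a_k's_k^m).\label{eq:new2}
\end{gather}

Let $y_k$ be the mean of $f_k$ on $\bD_{8s_k}(z_k)$. Let $V_k'$ be the image of $V_k\mres\bC_{4s_k}(z_k)$ under $x\mapsto(x-(z_k,y_k))/s_k$. Its height tends to zero by Lemma~\ref{lem:columns}(i) and~\eqref{eq:point}. By~\eqref{eq:new1}, the masses are bounded, $V_k'\rightharpoonup v(T,1)$, and $\int|S-T|^q\,dV_k'\le Ca_k'$. The mean curvature of $V_k'$ has $L^p$ norm at most $s_k^\alpha a_k^{1/q}$. So $(\Psi_k,V_k',Ca_k')$ is a flat sequence, and it concentrates by the definition of $a_k'$.

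Let $W':=W\cap\ell^\perp$, a proper subspace of $W$ containing $T$. On a compact set disjoint from $B^{-1}(W')$, the function in~\eqref{eq:new2} is bounded below by a positive constant for large $k$. Thus the new sequence is carried by $W'$, contradicting the choice of $W$.
\end{proof}

\section{Proof of the main theorem}

We first deduce decay of the tilt-excess along flat sequences, and then iterate.

\begin{lemma}\label{lem:decay}
For a normalized flat sequence with $\|H_k\|_{L^p}^q=o(a_k)$, there are planes $T_k$ such that
\[
\limsup_{k\to\infty}a_k^{-1}\int_{\bC_\tau\times\G}|S-T_k|^q\,dV_k\le C\tau^{m+q}\qquad\text{for }\tau\in(0,1].
\]
Here $C$ depends only on $N$, $q$, and the norm and Legendre--Hadamard constant of $A$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lip}, Proposition~\ref{prop:key}, and a diagonal argument, we can choose approximations $f_k$ with $\operatorname{Lip}f_k\to0$ and $\bb_k(\bD_3)=o(a_k)$. Then $\int_{\bD_3}|Df_k|^q\le C(N,q)a_k$ for large $k$, and $|DF_{\Psi_k}(Df_k)-ADf_k|\le o(1)|Df_k|$. Consider the last $n$ rows of~\eqref{eq:div}, and write $h_k\mres\bD_3$ as the divergence of its potential. Using \eqref{eq:graph} and~\eqref{eq:h}, we get
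\[
\dv(ADf_k+g_k'+g_k'')=0\quad\text{in }\bD_3,\qquad\|g_k'\|_{L^q(\bD_3)}^q+|g_k''|(\bD_3)=o(a_k).
\]
Extend $g_k',g_k''$ by zero. Mollify them and $f_k$ at a scale so small that $f_k$ changes by $o(a_k^{1/q})$ in $W^{1,q}(\bD_2)$. The equation persists in $\bD_2$, and we keep the notation.

Let $u_k$ be the mean-zero solution of $\dv(ADu_k+g_k'+g_k'')=0$ on the torus $\R^m/10\mathbb Z^m$. By LH and the Calder\'on--Zygmund estimates,
\[
\|u_k\|_{L^1}=o(a_k^{1/q}),\qquad Du_k=U_k'+U_k'',\qquad\|U_k'\|_{L^q}^q+\|U_k''\|_{L^{1,\infty}}=o(a_k).
\]
The map $v_k:=f_k-u_k$ solves $\dv(ADv_k)=0$ in $\bD_2$. Poincar\'e's inequality for $f_k$ and interior estimates give $|Dv_k|+|D^2v_k|\le Ca_k^{1/q}$ on $\bD_1$. In particular $|Du_k|\le1$ there for large $k$, so $|Du_k|\le|U_k'|+\min\{1,|U_k''|\}$. Since $q>1$,
\[
\int_{\bD_1}|Df_k-Dv_k|^q\le C\|U_k'\|^q_{L^q}+C\|U_k''\|_{L^{1,\infty}}=o(a_k).
\]
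Hence $\int_{\bD_\tau}|Df_k-Dv_k(0)|^q\le C\tau^{m+q}a_k+o(a_k)$. As $\bb_k(\bD_3)=o(a_k)$, the planes $T_k:=\gr Dv_k(0)$ have the required property.
\end{proof}

For a varifold $V$ with $\Phi$-mean curvature $H_\Phi$, define
\[
E(x,r,S):=\Bigl(r^{-m}\int_{B_r(x)}|T_{x'}V-S|^q\,d\|V\|(x')\Bigr)^{\frac1q},\qquad\Lambda(x,r):=r^\alpha\|H_\Phi\|_{L^p(B_r(x),\|V\|)} .
\]

\begin{proposition}\label{prop:step}
There are a $C^2$ neighborhood $\cU$ of $\Psi$ and constants $\tau\in(0,\frac12)$ and $\ve_1,C_1>0$ with the following property. Let $\Phi\in\cU$, and let $V$ be integral in $B_r(x)$, with
\[
x\in\spt\|V\|,\qquad\|V\|(B_r(x))\le(2-\tfrac\kappa2)\omega_mr^m,\qquad E(x,r,S)+\Lambda(x,r)\le\ve_1 .
\]
Then $\|V\|(B_{\tau r}(x))\le\frac32\omega_m(\tau r)^m$, and there is $S'\in\G$ with
\[
E(x,\tau r,S')\le\tfrac12\tau^\alpha E(x,r,S)+C_1\Lambda(x,r).
\]
\end{proposition}

\begin{proof}
Fix a small $\tau$, to be specified in terms of $\Psi,p,\kappa$. Suppose that there are counterexamples $(\Phi_k,V_k,S_k)$ with $x=0$, $r=1$, $\Phi_k\to\Psi$, $\ve_1=1/k$, and $C_1=k$. Write $E_k,\Lambda_k$ for their excess and curvature in $B_1$. Along a subsequence, $S_k\to S_\infty$. By Lemma~\ref{lem:compact}, applied after a rotation, $V_k$ converges in $B_\varrho$ to $v(S_\infty,1)$, and so do the supports. The mass bound therefore holds for large $k$ if $\tau<\varrho$, and it is the decay that fails. Its failure for $S'=S_k$ gives $k\Lambda_k<\tau^{-m/q}E_k$. So $E_k>0$ and $\Lambda_k=o(E_k)$.

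Let $R_k$ normalize $\Phi_k$ at $S_k$. We may assume that $R_k$ converges. The normalized integrands then converge in $C^2$ to a normalization of $\Psi$ at $S_\infty$, which again satisfies the hypotheses of Theorem~\ref{thm:main}. Choose $\varrho'=\varrho'(\Psi,\kappa)>0$ with $B_{5\varrho'}\subset R_k(B_{\varrho/2})$. Restrict $(R_k)_\#V_k$ to $\{|z|<4\varrho',\,|y|<\varrho'\}$ and dilate by $1/\varrho'$. For large $k$ the supports stay away from the top and bottom of this cylinder, so we obtain a normalized flat sequence with $a_k=CE_k^q$.

If $\tau$ is small, Lemma~\ref{lem:decay} gives planes $S_k'$ with $E(0,\tau,S_k')\le C_2\tau E_k$ for large $k$. By the compactness of $\G$, the ellipticity constants of all normalizations of $\Psi$ are uniformly controlled. So $C_2$ depends neither on $\tau$ nor on the sequence. Having chosen $\tau$ with $C_2\tau\le\frac12\tau^\alpha$, we reach a contradiction.
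\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $x_0=0$ and $r=1$.

\smallskip\noindent\textbf{Step 1: Iteration.}
Choose $\gamma_0\in(0,\frac14)$ so that $r_0:=2-\gamma_0$ satisfies $(2-\kappa)2^m\le(2-\frac\kappa2)r_0^m$. Fix $x\in\spt\|V\|\cap B_{\gamma_0}$ and put $r_j:=\tau^jr_0$. Then $E(x,r_0,S_0)\le C\cE$ and $\Lambda(x,r_j)\le C\tau^{j\alpha}\cE$. Since $\frac32\le2-\frac\kappa2$, Proposition~\ref{prop:step} reproduces its own mass hypothesis. If $\ve_\star$ is small, it gives by induction planes $S_j$ for which $E_j:=E(x,r_j,S_j)$ satisfies
\[
E_{j+1}\le\tfrac12\tau^\alpha E_j+C\tau^{j\alpha}\cE,\qquad\text{and hence}\qquad E_j\le C\tau^{j\alpha}\cE .
\]

\smallskip\noindent\textbf{Step 2: H\"older continuity of the tangent planes.}
By Lemma~\ref{lem:density} and Step 1, $c_0s^m\le\|V\|(B_s(x))\le Cs^m$ for $s\le r_0$. Therefore $|S_{j+1}-S_j|\le C\tau^{j\alpha}\cE$, and $S_j$ converges to a plane $S^x$ with
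\[
|S^x-S_0|\le C\cE,\qquad E(x,s,S^x)\le Cs^\alpha\cE\quad\text{for }s\le r_0 .
\]
For two such points $x,x'$ at distance $d$, integrating over $B_d(x')\subset B_{2d}(x)$ gives $|S^x-S^{x'}|\le C\cE d^\alpha$. By Lebesgue's differentiation theorem, $T_xV=S^x$ for $\|V\|$-a.e.\ $x\in B_{\gamma_0}$.

\smallskip\noindent\textbf{Step 3: Graphicality.}
Put $\gamma_\star:=\frac1{10}\min\{\varrho,\gamma_0\}$ and use orthonormal coordinates with $S_0=T$. We claim that, after shrinking $\cU$ and $\ve_\star$, the varifold $V$ is the multiplicity-one graph of a $1$-Lipschitz map $f$ in $\{|z|<3\gamma_\star,\,|y|<\gamma_\star\}$.

Otherwise, take counterexamples with $\Phi_k\to\Psi$ and $\cE_k\to0$, for which the rotations taking the reference planes to $T$ converge. By Lemma~\ref{lem:compact}, a subsequence of their restrictions to $\{|z|<4\gamma_\star,\,|y|<\gamma_\star\}$, dilated by $1/\gamma_\star$, is flat for suitable $a_k$. By Step 2, for each $\delta>0$ we have $\bt_k^\delta=0$ when $k$ is large. Lemma~\ref{lem:lip}, which requires no normalization, gives $\bb_k=0$. This is a contradiction.

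Since $0\in\spt\|V\|$, we have $f(0)=0$. Moreover, $\gr Df(z)=S^{(z,f(z))}$ for a.e.\ $z$. The bounds of Step 2 now give $f\in C^{1,\alpha}$ and~\eqref{eq:main}.
\end{proof}

\begin{remark}\label{rmk:final}
(i) Suppose that a $C^2$ integrand $\Psi$ satisfies AC but not LH. Then the conclusion of Theorem~\ref{thm:main} fails for $\Phi=\Psi$. Indeed, AC implies polyconvexity \cite[Theorem 1.16]{DLY}, so $D^2F$ is nonnegative on rank-one matrices. In suitable orthonormal coordinates there are thus unit vectors $v,\xi$ with $(D^2F(0)(v\otimes\xi))\xi=0$. For fixed $j$, the graph of $f=tj^{-1}\sin(j\xi\cdot z)\,v$ has mean curvature $o(t)$ as $t\downarrow0$. Hence $\cE\le Ct$ for small $t$, with $C$ independent of $j$, while $[Df]_{C^{0,\alpha}}\ge cj^\alpha t$ for large $j$.

(ii) If $\Phi\in\cU$ and $V$ is integral with $H_\Phi\in L^p_{\rm loc}$, the hypotheses of Theorem~\ref{thm:main} hold at small scales around $\|V\|$-a.e.\ point of density one. In particular, the partial regularity theorem for Lipschitz graphs of~\cite{DT} extends to these integrands.

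(iii) We do not know whether $C^{2,\beta}$ can be weakened to $C^2$ in case (a). The argument says nothing about points of higher multiplicity.
\end{remark}

\section{Examples beyond the quadratic exposed condition}

We modify the area integrand near one plane, so that its Hessian there degenerates in a single direction of rank two.

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
\textbf{Step 1: Construction.}
Let $X_0:=(e_1\otimes e_1+e_2\otimes e_2)/\sqrt2\in\R^{n\times m}$, $s:=\la X,X_0\rg$, and $\varphi(s):=1-e^{-s^2/2}$. Choose $\chi\in C_c^\infty(\R^{n\times m};[0,1])$ with $\chi(0)=1$ and $1-\chi(X)\ge c\min\{1,|X|^2\}$. For $R\ge1$, set
\[
h(X):=\varphi(s)\chi(X/R),\qquad u(X):=\min\{1,s^2\}+1-\chi(X/R).
\]
We have $\varphi''(s)\chi(X/R)\le1-cu$ for some $c\in(0,\frac12)$ independent of $R$. The terms of $D^2h$ in which $\chi$ is differentiated are bounded by $Cu/R$, because $\varphi+|\varphi'|^2\le C\min\{1,s^2\}$ and $|D\chi|^2\le C(1-\chi)$. Fixing $R$ large, we get, with a new constant $c>0$,
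\[
h(0)=0,\quad Dh(0)=0,\quad D^2h(0)=X_0\otimes X_0,\quad D^2h(X)\le\bigl(1-c\min\{1,|X|^2\}\bigr)\mathrm{Id}.
\]
For small $\ve>0$, define $\Psi(\gr X):=\exp(-\ve^2h(X/\ve))$, and $\Psi:=1$ on all other planes. This integrand is smooth and normalized. It equals $1$ outside an $O(\ve)$ neighborhood of $T$, and it tends to $1$ in $C^1$ as $\ve\downarrow0$.

\smallskip\noindent\textbf{Step 2: SAC and LH hold.}
Put $P_X:=D\log F(X)$. As in~\cite[Section 4.1]{DFT}, formula~\eqref{eq:graph} gives
\begin{equation}\label{eq:sac}
m-\tr(\Pi_{\gr X}\Pi_{\gr Y})=\la X-Y,P_X-P_Y\rg+\tr\bigl((X-Y)^tP_Y(X-Y)^tP_X\bigr).
\end{equation}
Let $\ve\le r_1\le1$ and $|X|\le r_1$. Since $D^2\log\cA(X)\ge(1-C|X|^2)\mathrm{Id}$, we have
\[
|P_X|\le C|X|,\qquad D^2\log F(X)\ge(cr_1^{-2}-C)|X|^2\,\mathrm{Id},
\]
with constants independent of $\ve$ and $r_1$. Also $\int_0^1|Y+t(X-Y)|^2dt\ge\frac16(|X|^2+|Y|^2)$. So we can fix $r_1$ such that~\eqref{eq:sac} is at least $(|X|^2+|Y|^2)|X-Y|^2$ whenever $|X|,|Y|\le r_1$.

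For any other pair of distinct planes $S,S'$ and small $\ve$, either $\Psi=1$ near both, or $|S-S'|\ge cr_1$. In the first case, $m-\tr(\Pi_S\Pi_{S'})=\frac12|S-S'|^2$. In the second, the same identity holds up to an error that tends to zero uniformly with $\ve$. Thus SAC holds for small $\ve$.

For $0<|X|\le r_1$, the Hessian of $\log F$, and hence that of $F$, is positive definite. At the origin, $A=\mathrm{Id}-X_0\otimes X_0$ is positive on rank-one matrices, because $X_0$ is a unit matrix of rank two. Near all remaining planes, $\Psi$ is the area integrand. This proves LH.

\smallskip\noindent\textbf{Step 3: QEC fails.}
Suppose that $\cN T=0$ and $\la\cN,B_\Psi\rg\ge0$. By~\eqref{eq:J}, only the block $\cN_{22}$ can be nonzero. Since $AX_0=0$, formula~\eqref{eq:graph} gives
\[
\cA(tX_0)\la\cN,B_\Psi(\gr tX_0)\rg=t\la\cN_{22},DF(tX_0)X_0^t\rg=o(t^2).
\]
So there is no quadratic lower bound at $T$.

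\smallskip\noindent\textbf{Step 4: Nearby integrands violate AC.}
The powers $\Psi^{1+\sigma}$ converge smoothly to $\Psi$ as $\sigma\downarrow0$. For $\sigma>0$, the function $F_{\Psi^{1+\sigma}}$ equals $\cA\ge1$ on the hyperplane $\{s=0\}$. It takes values below $1$ on both sides of this hyperplane, since $F_{\Psi^{1+\sigma}}(tX_0)=1-\frac\sigma2t^2+o(t^2)$.

Let $\Phi$ be any integrand sufficiently close to $\Psi^{1+\sigma}$ in the uniform norm. Then the coercive function $F_\Phi$ attains its minimum over each half-space $\{\pm s\ge0\}$ at an interior point $X_\pm$. Since $DF_\Phi(X_\pm)=0$, formula~\eqref{eq:graph} shows that both matrices $B_\Phi(\gr X_\pm)$ have range $T$. Their average has rank at most $m$, so $\Phi$ violates AC.
\end{proof}

\end{document}
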